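# Ax–Kochen/Ershov with defect: decidability of $\mathbb Q_p^{\rm ab}$ and of the perfect hull of $\mathbb F_p((t))$, and the burden of tame fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Galois-equivariant embedding theorem for an elementary class of henselian fields containing all perfectoid fields and all nontrivially valued tame fields of residue characteristic $p$. It yields Ax–Kochen/Ershov principles, down to the residue field and value group, for fields with defect. We deduce that $\mathbb Q_p^{\rm ab}$, $\mathbb Q_p(\zeta_{p^\infty})$, $\mathbb Q_p(p^{1/p^\infty})$ and the perfect hull of $\mathbb F_q((t))$ are decidable. We also prove Sinclair's burden formula for all tame fields of residue characteristic $p$ and all bounded perfectoid fields. This proves one direction of a conjecture of Anscombe and Boissonneau on NTP$_2$ henselian fields and refutes the other.

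## 1. Introduction

### Previous results

Sinclair [Sin] proved that if a henselian field $K$ eliminates field quantifiers in the Denef–Pas language, then
$$\operatorname{bdn}(K)=\operatorname{bdn}(vK)+\operatorname{bdn}(Kv).$$
This sharpens Chernikov's NTP$_2$ transfer theorem [Ch]. Versions for the leading term structure $\mathrm{RV}$ are due to Chernikov–Simon [CS] and Touchard [To]. These results rest on relative quantifier elimination, and they leave out two central classes of residue characteristic $p$.

*Tame fields.* Kuhlmann [K3] proved Ax–Kochen/Ershov (AKE) principles for tame fields, but NTP$_2$ remained open even for $\mathbb F_p((t^{\mathbb Q}))$. Anscombe and Boissonneau obtained an elimination theorem for this field. They conjectured that a henselian valued field of positive characteristic is NTP$_2$ if and only if it is tame with NTP$_2$ residue field [AB, Conjecture 5.4].

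*Perfectoid fields.* These usually have defect. Kartas [Ka] reduced the decidability of $\mathbb Q_p(\zeta_{p^\infty})$, $\mathbb Q_p(p^{1/p^\infty})$ and $\mathbb Q_p^{\rm ab}$ to that of perfect hulls of Laurent series fields. Jahnke–Kartas [JK] and Jahnke–Ketelsen–Vermeulen [JKV] proved AKE principles down to the value group and a nonreduced ring $\mathcal O/(\varpi)$. These reductions leave the theory of that ring undetermined. To my knowledge, decidability was open for every field listed in Theorem A.

### New results

**Theorem A.** *The valued fields*
$$\mathbb Q_p^{\rm ab},\qquad \mathbb Q_p(\zeta_{p^\infty}),\qquad \mathbb Q_p(p^{1/p^\infty}),\qquad \mathbb F_q((t))^{1/p^\infty}$$
*and their completions have decidable first-order theories. In the last case one may add a constant for $t$. For any perfect field $k$ of characteristic $p$, the valued field $k((t))^{1/p^\infty}$ is decidable if and only if $k$ is.*

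Explicit axioms are given in Section 5. They use the following class.

**Definition.** A perfect, nontrivially valued henselian field $K$ of residue characteristic $p$ is *nearly tame* if $vK$ is $p$-divisible and the following holds. For every finite Galois extension $L/K$, every $\sigma\ne1$ in $\operatorname{Gal}(L/K)$ and every $\varepsilon>0$ in $vK$, there is $a\in L^\times$ with
$$v(\sigma a/a-1)<\varepsilon .$$

Let $G_K$ be the absolute Galois group, $P_K$ its wild inertia subgroup, and $T_K=G_K/P_K$. For a finite simple continuous $\mathbb F_p[T_K]$-module $\Lambda$, put
$$d_K(\Lambda)=\dim_{\mathbb F_p}\operatorname{Hom}_{G_K}(P_K,\Lambda)\in\mathbb N\cup\{\infty\}.$$
These numbers vanish for tame fields. Call $K$ *fully wild* if they are all infinite. The fields in Theorem A are nearly tame and fully wild.

Theorem 4.2 shows that, over a suitable base field, $\mathrm{RV}$ together with $d$ determines the theory of a nearly tame field. The following is a special case.

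**Theorem B.** *Let $K,K'$ be nearly tame and fully wild.*

1. *If both have characteristic $p$, then $K\equiv K'$ if and only if $Kv\equiv K'v$ and $vK\equiv vK'$.*
2. *If $K\subseteq K'$, in either characteristic, then $K\preceq K'$ if and only if $Kv\preceq K'v$, $vK\preceq vK'$, and $P_{K'}\to P_K$ is onto.*

A field is *bounded* if it has finitely many extensions of each degree.

**Theorem C.** *Let $K$ be nearly tame, and either tame or bounded. Then*
$$\operatorname{bdn}(K)=\operatorname{bdn}(\mathrm{RV}(K)),$$
*also when $\mathrm{RV}(K)$ carries extra structure. In the Denef–Pas language, $\operatorname{bdn}(K)=\operatorname{bdn}(vK)+\operatorname{bdn}(Kv)$. In particular:*

1. *The valued field $K$ is NTP$_2$ if and only if $Kv$ is.*
2. *$\mathbb F_q((t^{\mathbb Q}))$ has burden $1$.*
3. *There is a perfect henselian field of characteristic $p$ that has burden $1$ and has defect.*

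Thus the "if" direction of the Anscombe–Boissonneau conjecture is true, and the "only if" direction fails even for perfect fields. We do not decide the theory of $\mathbb F_p((t))$ itself, nor classify all NTP$_2$ henselian fields.

### Method

Instead of embedding fields into $K$, we embed algebraically closed valued fields with a $G_K$-action into $\bar K$. Over an algebraically closed base, two theorems of Kuhlmann show that the relevant embeddings of a one-variable function field form a disc. An equivariant embedding is a fixed point of $G_K$ on that disc. We find one by averaging a coordinate.

The overall plan follows the embedding lemma for PAC fields [FJ, Ch. 20]. The averaging is in the spirit of Tate [Ta], and the use of infinitesimal coarsenings comes from [JK].

## 2. Preliminaries

All valued fields have residue characteristic $p$. Embeddings of valued fields respect the valuations, and homomorphisms of profinite groups are continuous. We write $\bar K$ for the algebraic closure and $D(c,r)=\{s:v(s-c)\ge r\}$ for a closed ball.

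Put $\mathrm{RV}(K)=K^\times/(1+\mathfrak m)$, with quotient map $\mathrm{rv}$, and set $\mathrm{rv}(0)=0$. The structure $\mathrm{RV}(K)$ includes the field $Kv$, the ordered group $vK$, and the exact sequence
$$1\to (Kv)^\times\to \mathrm{RV}(K)\to vK\to0 .$$
Embeddings of RV-structures respect all of this. We use four standard facts.

**(F1) Ramification theory** [EP, Ch. 5]. Let $B$ be an algebraic closure of a valued field $E$, with an extension of $v$. Let $\mathcal D(B/E)$ be the group of valuation-preserving automorphisms of $B$ over $E$. The map
$$\mathcal D(B/E)\to\operatorname{Aut}(\mathrm{RV}(B)/\mathrm{RV}(E))$$
is onto, and its kernel $P(B/E)$ is pro-$p$. The target is an extension of the absolute Galois group of $Ev$ by a group of order prime to $p$, so it has $\operatorname{cd}_p\le1$.

For perfect henselian $K$, the source, kernel and target are $G_K$, $P_K$ and $T_K$. Such a field is *tame* if $P_K=1$; its value group is then $p$-divisible. The image of $P_K$ in a finite Galois group $\operatorname{Gal}(L/K)$ is
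$$\{\sigma: v(\sigma a/a-1)>0\text{ for all }a\in L^\times\}.$$
Finite extensions of a given degree, with their valuations and automorphisms, are uniformly interpretable in $K$. Hence nearly tame fields form a recursively axiomatized class. Also, $G_{K'}\to G_K$ and $P_{K'}\to P_K$ are onto when $K\preceq K'$.

**(F2)** Every isomorphism $\mathrm{RV}(E)\to\mathrm{RV}(E')$ extends to an isomorphism $\mathrm{RV}(\bar E)\to\mathrm{RV}(\bar E')$. To see this, first extend it to the algebraic closure of the residue field, and then use the divisibility of $\mathrm{RV}(\bar E')$. Inside the RV-structure of a larger algebraically closed field, $\mathrm{RV}(\bar E)$ is determined by $\mathrm{RV}(E)$: it consists of the elements with a positive power in $\overline{Ev}^{\times}\cdot\mathrm{RV}(E)$.

**(F3)** If $\operatorname{cd}_pG\le1$, then homomorphisms from $G$ lift through epimorphisms of profinite groups with pro-$p$ kernel. Closed subgroups of $G$ also have $\operatorname{cd}_p\le1$ [Se, I.3].

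**(F4) Special models** [Ho, §10.4]. Any two infinite structures have special elementary extensions of a common cardinality $\kappa$, of arbitrarily large cofinality. Such models are $\operatorname{cf}\kappa$-saturated and strongly $\operatorname{cf}\kappa$-homogeneous. They remain special after naming fewer than $\operatorname{cf}\kappa$ constants. Infinite structures interpretable in them are special of cardinality $\kappa$. Elementarily equivalent special models of the same cardinality are isomorphic.

**Lemma 2.1.** *The following are nearly tame:*

- *(a) nontrivially valued tame fields;*
- *(b) perfect henselian fields of characteristic $p$ and rank one;*
- *(c) henselian fields of characteristic $0$ and rank one with perfectoid completion.*

*Proof.* In each case the value group is $p$-divisible. Part (a) follows from (F1). For (b), take $a$ with $\sigma a\neq a$. Replacing $a$ by $a^{1/p^n}$ divides $v(\sigma a/a-1)$ by $p^n$.

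For (c), completion and tilting preserve finite Galois groups [Sc, §3]. By (b), there is $b$ in the tilt of $\hat L$ with $v(\sigma b/b-1)<\min(\varepsilon,vp)$. The map $\sharp$ is multiplicative, equivariant, value-preserving, and additive modulo $p$ on integral elements. So $b^\sharp$ satisfies the same inequality, as does any sufficiently close $a\in L$. ∎

**Lemma 2.2.** *Let $K$ be nearly tame and $\aleph_1$-saturated, and let $0<\varepsilon\in v\bar K$.*

- *(a) $\operatorname{cd}_pG_K\le1$.*
- *(b) Let $L/K$ be finite Galois, let $\emptyset\ne S\subseteq\operatorname{Gal}(L/K)$, and let $u_\sigma\in\bar K$ have value $0$ for $\sigma\in S$. Then there is $a\in L^\times$ with $v\big(\sum_{\sigma\in S}u_\sigma\,\sigma a\big)<v(a)+\varepsilon$.*
- *(c) If $L/K$ is finite and the ball $D(c,r)\subseteq\bar K$ is $G_L$-stable, then $D(c,r-\varepsilon)$ meets $L$.*

*Proof.* By $p$-divisibility and saturation, there is $\eta>0$ in $vK$ with $n\eta<\min(\varepsilon,vp)$ for all $n$. Let $w$ be the coarsening of $v$ by the convex hull of $\mathbb Z\eta$. It is henselian, of residue characteristic $p$.

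For $\sigma\in\operatorname{Gal}(L/K)$, let $\chi_\sigma:L^\times\to(\bar Kw)^\times$ send $a$ to the $w$-residue of $\sigma a/a$. The definition of nearly tame, applied to $\tau^{-1}\sigma$ and $\eta$, shows that $\chi_\sigma\neq\chi_\tau$ for $\sigma\ne\tau$. So $w$ has trivial wild inertia, and (F1) gives (a).

By linear independence of characters, $\sum_{S}u_\sigma\,\sigma a/a$ has nonzero $w$-residue for some $a$. This gives (b).

For (c), choose a finite Galois extension $L'/K$ containing $L$ and $c$. Apply (b) with $S=\operatorname{Gal}(L'/L)$ and $u_\sigma=1$. Then $\sum_S\sigma(ac)\big/\sum_S\sigma a$ lies in $L\cap D(c,r-\varepsilon)$. ∎

## 3. The equivariant embedding theorem

### Two lemmas over algebraically closed fields

Let $U$ be algebraically closed and nontrivially valued, and let $D\subseteq U$ be a closed ball. Suppose that $a_i\in U(Y)$ have no poles on $D$, that $e\in\mathcal O_U$, and that for all $s\in D$,
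$$Q_s(X)=X^n+\sum_{i<n}a_i(s)X^i\in\mathcal O_U[X],\qquad v(Q_s(e))>0=v(Q_s'(e)).$$
Let $\theta(s)$ be the unique root of $Q_s$ with the same residue as $e$. A *Nash function* on $D$ is a function
$$f(s)=\sum_{i<n}c_i(s)\theta(s)^i,$$
where the $c_i\in U(Y)$ have no poles on $D$. Its derivative is given by implicit differentiation. Nash functions with the same $\theta$ form a $U$-vector space.

**Lemma 3.1.** *Let $f$ be an injective Nash function on $D(c,r)$ with $u=f'(c)\ne0$. Then $f(D(c,r))=D(f(c),r+vu)$. Moreover, for $\delta\ge0$ and distinct $s,t\in D(c,r+\delta)$,*
$$v\left(\frac{f(s)-f(t)}{s-t}-u\right)>vu+\delta .$$

*Proof.* For fixed $n$ and bounded degrees of the rational functions, this is a first-order statement. The theory of algebraically closed nontrivially valued fields with given characteristic and residue characteristic is complete. So we may assume that $U$ is complete of rank one and, after rescaling, that $c=0$ and $r=0$.

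Rational functions without poles on $\mathcal O_U$ lie in the Tate algebra $U\langle Y\rangle$. By the maximum principle, the $a_i$ lie in $\mathcal O_U\langle Y\rangle$, the element $Q_Y(e)$ has Gauss norm $<1$, and $Q_Y'(e)$ is a unit of $\mathcal O_U\langle Y\rangle$. Hensel's lemma gives $\theta\in\mathcal O_U\langle Y\rangle$. Hence $f\in U\langle Y\rangle$.

The function $f-f(0)$ has exactly one zero on $\mathcal O_U$, and that zero is simple. By Weierstrass preparation,
$$f=f(0)+u\Big(Y+\sum_{j\ge2}g_jY^j\Big),\qquad v(g_j)>0 .$$
The inequality follows at once. Weierstrass preparation applied to $f-f(0)-ub$, for $b\in\mathcal O_U$, gives the image. ∎

**Lemma 3.2.** *Let $A$ be an algebraically closed valued field, and let $E$ be the henselization of a valued function field of transcendence degree one over $A$. There is $y\in E\setminus A$ such that $E/A(y)^h$ is finite and unramified, and one of the following holds:*

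- *(i) $E/A$ is immediate;*
- *(ii) $vy\notin vA$;*
- *(iii) $vy=0$, and the residue of $y$ is transcendental over $Av$.*

*Every finite subset of $E$ lies in $A(y)[\theta]$, for some root $\theta\in E$ of a monic $Q\in\mathcal O_{A(y)}[X]$ with $v(Q'(\theta))=0$.*

Here "unramified" includes defectless, with separable residue extension.

*Proof.* Kuhlmann's henselian rationality theorem [K2, Theorem 1.1] says that an immediate function field of transcendence degree one over a tame field $A$ lies in $A(y)^h$, for one of its elements $y$. This covers (i).

If $E/A$ is not immediate, there are two possibilities. Either $vE/vA\cong\mathbb Z$ and $Ev=Av$, or $vE=vA$ and $Ev/Av$ is a function field in one variable. In the first case choose $y$ whose value generates $vE/vA$. In the second, choose $y$ lifting a separating element of $Ev/Av$.

The generalized stability theorem [K1, Theorem 1.1] says that a function field without transcendence defect over a defectless field is defectless. Hence $A(y)^h$ is defectless, and $E/A(y)^h$ is unramified.

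Finally, $\mathcal O_E$ is ind-étale over $\mathcal O_{A(y)}$. The last assertion is therefore the local structure theorem for étale algebras [Ra, Ch. V]. ∎

### The fixed point argument

For the rest of this section, $\kappa$ is uncountable, $K$ is nearly tame and $\kappa$-saturated, and $G=G_K$. A *$G$-field* is a valued field on which $G$ acts by value-preserving automorphisms, with open stabilizers. The action need not be faithful.

**Proposition 3.3.** *Let $A\subseteq\bar K$ be algebraically closed and $G$-stable, with $|A|<\kappa$. Let $E$ be a $G$-field extending the $G$-field $A$, of the form in Lemma 3.2. Every equivariant embedding $\iota:\mathrm{RV}(E)\to\mathrm{RV}(\bar K)$ over $\mathrm{RV}(A)$ is induced by an equivariant embedding $E\to\bar K$ over $A$.*

*Proof.* Let $\mathcal X$ be the set of all embeddings $\phi:E\to\bar K$ over $A$ that induce $\iota$. The group $G$ acts on $\mathcal X$ by $\sigma*\phi=\sigma\phi\sigma^{-1}$. We need a fixed point.

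**Step 1: $\mathcal X$ is a disc.** Take $y$ from Lemma 3.2, and put
$$D=\{s\in\bar K:\ \mathrm{rv}(s-a)=\iota(\mathrm{rv}(y-a))\text{ for all }a\in A\}.$$
Then $D\cap A=\emptyset$. Polynomials over $A$ split, so for each $s\in D$ the map $y\mapsto s$ is an embedding of $A(y)$ inducing $\iota$. By Hensel's lemma, it has a unique extension to $E$ inducing $\iota$ on $Ev$. Since $\mathrm{RV}(E)=(Ev)^\times\cdot\mathrm{RV}(A(y))$, the map $\phi\mapsto\phi(y)$ is a bijection $\mathcal X\to D$. We transport the action $*$ to $D$.

In cases (ii) and (iii), $D$ is the open ball $\{s:\mathrm{rv}(s)=\iota(\mathrm{rv}\,y)\}$.

In case (i), $D$ is the intersection of the balls $D(a,v(y-a))$ for $a\in A$. They form a chain with no smallest member. Choose a finite extension $L_0/K$ such that $G_{L_0}$ fixes $y$. Each ball in the chain is $G_{L_0}$-stable and properly contains another one, so it meets $L_0$ by Lemma 2.2(c). By saturation, $D$ meets $L_0$.

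In all cases, we may therefore fix $c\in D$ and write
$$D=\{s: v(s-c)>\gamma\text{ for all }\gamma\in\Gamma_0\},\qquad \Gamma_0\subseteq v\bar K,\quad |\Gamma_0|<\kappa .$$
By saturation and $p$-divisibility of $vK$, the set of $r\in v\bar K$ strictly above $\Gamma_0$ is nonempty and has no least element. So $D$ is a union of closed balls about $c$, none of which is largest.

**Step 2: $G$ acts isometrically.** For $b\in E$, define $f_b:D\to\bar K$ by $f_b(\phi(y))=\phi(b)$. Then
$$f_{\sigma b}(\sigma*s)=\sigma(f_b(s)).\tag{1}$$
By Lemma 3.2, on any closed ball in $D$, finitely many $f_b$ are Nash functions with a common $\theta$. For $e$, take a lift of the image under $\iota$ of the residue of $\theta$. Their derivatives are $f_b'=f_{db/dy}$.

Choose a finite Galois extension $L/K$ containing $c$ such that $G_L$ fixes $y$. Put $\Delta=\operatorname{Gal}(L/K)$. For $\sigma\in G_L$ we have $\sigma*s=\sigma s$, so the $*$-orbit of $c$ is finite.

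For $\sigma\in G$, the function $f_{\sigma y}$ depends only on the image of $\sigma$ in $\Delta$. By (1), $f_{\sigma y}(s)=\sigma(\sigma^{-1}*s)$, so it is injective. Since $E/A(\sigma y)$ is separable algebraic, $d(\sigma y)/dy\neq0$. Hence $u_\sigma:=f_{\sigma y}'(c)\ne0$.

Lemma 3.1, applied to each closed ball about $c$ in $D$, gives
$$v(\sigma^{-1}*s-\sigma^{-1}*t)=v(u_\sigma)+v(s-t)\qquad(s,t\in D).$$
Thus $\sigma\mapsto v(u_\sigma)$ is a homomorphism from a finite group to an ordered group. It is zero, so $G$ acts isometrically.

**Step 3: averaging.** Choose $r$ and $\varepsilon>0$ so that the orbit of $c$ lies in $D_0=D(c,r)$, and $D(c,r-2\varepsilon)\subseteq D$. Put $D_1=D(c,r-\varepsilon)$. Both $D_0$ and $D_1$ are stable under $*$.

By Lemma 2.2(b), there is $a\in L^\times$ such that $\lambda=\sum_{\sigma\in\Delta}u_\sigma\,\sigma a$ satisfies $v\lambda<va+\varepsilon$. Define
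$$z(s)=\sum_{\sigma\in\Delta}\sigma(a)\,f_{\sigma y}(s).$$
By (1), $z(\tau*s)=\tau(z(s))$ for all $\tau\in G$. Also $z'(c)=\lambda$.

Apply Lemma 3.1 to each $f_{\sigma y}$ on $D(c,r-2\varepsilon)$, with $\delta=\varepsilon$. For distinct $s,t\in D_1$, we get
$$v\left(\frac{z(s)-z(t)}{s-t}-\lambda\right)>va+\varepsilon>v\lambda .$$
So $z$ is injective on $D_1$. By Lemma 3.1 again,
$$z(D_0)=D(z(c),r+v\lambda),\qquad z(D_1)=D(z(c),r+v\lambda-\varepsilon).$$
The first ball is stable under the ordinary action of $G$. By Lemma 2.2(c), there is $s\in D_1$ with $z(s)\in K$. Then $z(\tau*s)=z(s)$ for all $\tau\in G$, and injectivity gives $\tau*s=s$. ∎

**Theorem 3.4 (equivariant embedding theorem).** *Let $A\subseteq\bar K$ be algebraically closed and $G$-stable. Let $B$ be an algebraically closed $G$-field extending $A$, with $|B|<\kappa$. Every equivariant embedding $\iota:\mathrm{RV}(B)\to\mathrm{RV}(\bar K)$ over $\mathrm{RV}(A)$ is induced by an equivariant embedding $B\to\bar K$ over $A$.*

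*Proof.* The field $B$ is algebraic over its fixed field $B^G$. By Zorn's lemma, it suffices to treat $B=\overline{A(x)}$ with $x\in B^G\setminus A$. Then $B$ is the directed union of the $G$-stable fields $A(x,S)^h$, for finite $G$-stable sets $S\subseteq B$. Proposition 3.3 applies to each of them.

For $b\in B$, let $L_b/K$ be the finite extension fixed by the stabilizer of $b$. Introduce a variable $X_b$ ranging over $L_b$, and impose the conditions
$$\begin{gathered}X_a=a\ \ (a\in A),\qquad X_{b+b'}=X_b+X_{b'},\qquad X_{bb'}=X_bX_{b'},\\ \mathrm{rv}(X_b)=\iota(\mathrm{rv}\,b),\qquad X_{\sigma b}=\sigma X_b .\end{gathered}\tag{2}$$
Each condition takes place in a finite extension of $K$, so it is a formula over $K$. For a given $b$, only finitely many conditions of the last kind are distinct. Thus (2) is a finitely satisfiable set of fewer than $\kappa$ formulas. A realization is the required embedding. ∎

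A *matching* between $K$ and $K'$ is a pair $(h,\iota)$. Here $h:G_K\to G_{K'}$ is an isomorphism, and $\iota:\mathrm{RV}(\bar K)\to\mathrm{RV}(\bar K')$ is an $h$-equivariant isomorphism carrying $\mathrm{RV}(K)$ onto $\mathrm{RV}(K')$. If the latter two carry extra structure, we require $\iota$ to preserve it.

**Corollary 3.5.** *Let $(h,\iota)$ be a matching between $\kappa$-saturated nearly tame fields $K,K'$. Let $f:A\to A'$ be an $h$-equivariant isomorphism inducing $\iota$, between Galois-stable algebraically closed subfields of $\bar K,\bar K'$ of size $<\kappa$. Then $f|_{A\cap K}\cup\iota|_{\mathrm{RV}(K)}$ is elementary.*

*Proof.* Any such $f$ maps $A\cap K$ onto $A'\cap K'$. Given $x\in K$, regard $\overline{A(x)}$ as a $G_{K'}$-field through $h$. Theorem 3.4 extends $f$ to this field. The same argument applies to $f^{-1}$. So the maps in the statement form a back-and-forth system. ∎

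## 4. Ax–Kochen/Ershov principles

To construct matchings, we show that the numbers $d_K$ determine the wild part of the Galois group.

**Lemma 4.1.** *Let $G\to Q\leftarrow G'$ and $Q\to T$ be epimorphisms of profinite groups, where $G,G',T$ have $\operatorname{cd}_p\le1$. Suppose that the kernels $P,P',R$ of the maps from $G,G',Q$ to $T$ are pro-$p$. Suppose also that, for every finite simple $\mathbb F_p[T]$-module $\Lambda$, the spaces*
$$\operatorname{Hom}_G(P,\Lambda)/\operatorname{Hom}_Q(R,\Lambda)\quad\text{and}\quad\operatorname{Hom}_{G'}(P',\Lambda)/\operatorname{Hom}_Q(R,\Lambda)$$
*have the same dimension, as cardinals. Then $G\cong G'$ over $Q$.*

*Proof.* By (F3), choose a section $T\to G$, and lift the composite $T\to Q$ to $G'$. This gives compatible decompositions $G=P\rtimes T$, $G'=P'\rtimes T$ and $Q=R\rtimes T$.

Let $V,V',V_0$ be the Frattini quotients of $P,P',R$. Their Pontryagin duals $W,W',W_0$ are discrete $\mathbb F_p[T]$-modules, with $W_0\subseteq W$ and $W_0\subseteq W'$.

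The profinite module $V$ is projective. Indeed, take an epimorphism $N\to N_1$ of profinite $\mathbb F_p[[T]]$-modules and a map $V\to N_1$. The resulting homomorphism $G\to N_1\rtimes T$ lifts to $N\rtimes T$ by (F3). Restricting to $P$ gives an equivariant lift $V\to N$. Hence $W$ is injective, and likewise $W'$.

Write $W=I\oplus W_1$ and $W'=I'\oplus W_1'$, where $I$ and $I'$ are injective hulls of $W_0$. Since $I$ and $W_0$ have the same socle,
$$\operatorname{Hom}_T(\Lambda^\vee,W_1)\cong\operatorname{Hom}_G(P,\Lambda)/\operatorname{Hom}_Q(R,\Lambda),$$
and similarly for $W_1'$. So $W_1$ and $W_1'$ have isomorphic socles. A discrete module is a union of finite submodules, so an injective one is the injective hull of its socle. Therefore $W\cong W'$ over $W_0$. Dually, $V\cong V'$ over $V_0$.

This isomorphism gives a homomorphism
$$G\to Y:=(V'\rtimes T)\times_{V_0\rtimes T}Q .$$
The natural map $G'\to Y$ is onto, because the Frattini subgroup of $P'$ maps onto that of $R$. Its kernel is pro-$p$. By (F3), we obtain $h:G\to G'$ over $Q$ inducing $V\cong V'$.

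The Frattini argument shows that $h:P\to P'$ is onto. This map has a section by (F3). The image of the section maps onto $V$, so it is all of $P$. Thus $h|_P$ is an isomorphism, and so is $h$. ∎

**Definability of $d_K$.** Let $\Lambda$ be a simple module over a finite quotient $\Delta$ of $T_K$. Since $G_K=P_K\rtimes T_K$, the elements of $\operatorname{Hom}_{G_K}(P_K,\Lambda)$ are exactly the restrictions to $P_K$ of the homomorphisms $G_K\to\Lambda\rtimes\Delta$ over $\Delta$.

A homomorphism from $G_K$ to a fixed finite group is coded by a finite Galois extension and an embedding of its Galois group. By (F1), agreement of two such homomorphisms on $P_K$ is a definable condition. So $\operatorname{Hom}_{G_K}(P_K,\Lambda)$ is interpretable in $K$, effectively in $(\Delta,\Lambda)$ and uniformly in the code of $G_K\to\Delta$. This has two consequences:

- Being fully wild is expressed by a recursive set of sentences.
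- In a special model of cardinality $\kappa$, the dimension of $\operatorname{Hom}_{G_K}(P_K,\Lambda)$ is finite or equal to $\kappa$.

By (F1) and (F2), an isomorphism $\mathrm{RV}(K)\to\mathrm{RV}(K')$ determines an isomorphism $T_K\to T_{K'}$ up to conjugacy. So it makes sense to ask whether it carries $d_K$ to $d_{K'}$.

**Theorem 4.2.** *Let $K,K'$ be special nearly tame fields of cardinality $\kappa$. Let $F$ be a common perfect henselian subfield, possibly trivially valued, with $|F|+\aleph_0<\operatorname{cf}\kappa$. Assume that $P_K\to P_F$ and $P_{K'}\to P_F$ are onto. Then $K\equiv_FK'$ if and only if there is an isomorphism $\mathrm{RV}(K)\to\mathrm{RV}(K')$ over $\mathrm{RV}(F)$ carrying $d_K$ to $d_{K'}$.*

*Proof.* The forward implication follows from (F4).

Conversely, extend the given isomorphism to $\iota:\mathrm{RV}(\bar K)\to\mathrm{RV}(\bar K')$. By (F1) and (F2), we may identify the copies of $\bar F$ in $\bar K$ and $\bar K'$ so that $\iota$ is the identity on $\mathrm{RV}(\bar F)$. Use $\iota$ to identify $T_K$ and $T_{K'}$ with one group $T$, and put $Q=G_F\times_{T_F}T$.

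By hypothesis, both $G_K$ and $G_{K'}$ map onto $Q$. The kernel of $Q\to T$ is $P_F$, and $\operatorname{Hom}_Q(P_F,\Lambda)$ has size $<\kappa$. The dimensions of $\operatorname{Hom}_{G_K}(P_K,\Lambda)$ and $\operatorname{Hom}_{G_{K'}}(P_{K'},\Lambda)$ are equal, and are finite or $\kappa$.

Lemmas 2.2(a) and 4.1 therefore give $h:G_K\cong G_{K'}$ over $Q$. Then $(h,\iota)$ is a matching, and $\mathrm{id}_{\bar F}$ is $h$-equivariant. Apply Corollary 3.5. ∎

**Corollary 4.3.** *Let $K,K'$ be nearly tame and fully wild, with a common perfect henselian subfield $F$. Suppose that $P_K\to P_F$ and $P_{K'}\to P_F$ are onto, that $vK/vF$ is torsion-free, and that $Kv\equiv_{Fv}K'v$ and $vK\equiv_{vF}vK'$. Then $K\equiv_FK'$.*

*Proof.* The hypotheses persist in elementary extensions, so assume that $K,K'$ are special as in Theorem 4.2. By (F4), identify the residue fields with one field $k$ over $Fv$, and the value groups with one group $\Gamma$ over $vF$.

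Now $\mathrm{RV}(K)$ and $\mathrm{RV}(K')$ are extensions of $\Gamma$ by $k^\times$, and $\mathrm{RV}(F)$ identifies their restrictions to $vF$. Their Baer difference $Y$ therefore has a splitting $s$ over $vF$. The quotient $Y/s(vF)$ is an extension of the torsion-free group $\Gamma/vF$ by $k^\times$. It splits, because the $\aleph_1$-saturated group $k^\times$ is pure-injective.

So $s$ extends to a splitting of $Y$. This gives $\mathrm{RV}(K)\cong\mathrm{RV}(K')$ over $\mathrm{RV}(F)$. Both functions $d$ are identically $\infty$, so Theorem 4.2 applies. ∎

*Proof of Theorem B.* For the "if" directions, apply Corollary 4.3 with $F=\mathbb F_p$ in (1) and with $F=K$ in (2). The converses follow from interpretability and (F1). ∎

## 5. Decidability

**Lemma 5.1.** *All the valued fields in Theorem A are nearly tame and fully wild.*

*Proof.* They are nearly tame by Lemma 2.1.

First let $K=k((t))^{1/p^\infty}$. Its groups $G,P,T$ are those of $k((t))$. Let $E$ be the maximal tame extension of $k((t))$, so that $vE=\mathbb Z_{(p)}$. With $\wp(x)=x^p-x$, Artin–Schreier theory gives an isomorphism of $T$-modules
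$$\operatorname{Hom}(P,\mathbb F_p)\cong E/\wp(E).$$

Let $\Lambda$ be a simple module over $\Delta=\operatorname{Gal}(L/k((t)))$, where $L\subseteq E$ is finite Galois. Let $N\subseteq L$ be the $\mathbb F_p$-span of a normal basis. Then $N\cong\mathbb F_p[\Delta]$ is finite and contains a copy of $\Lambda^\vee$.

Choose rapidly increasing integers $n_i$ prime to $p$, and put $N_i=\{t^{-n_i}b^p:b\in N\}\cong N$. The values of the nonzero elements of $N_i$ are negative and lie outside $p\,vE$. These sets of values are disjoint for different $i$. Hence $\sum_iN_i$ is direct and meets $\wp(E)$ only in $0$. So $d_K(\Lambda)=\infty$.

Completion and tilting preserve the absolute Galois group and its action on $\mathrm{RV}$ of the algebraic closure. For tilting, this is because $\sharp$ induces an equivariant isomorphism of RV-structures. So both operations preserve $d$.

The completions of $\mathbb Q_p(\zeta_{p^\infty})$ and $\mathbb Q_p(p^{1/p^\infty})$ tilt to the completion of $\mathbb F_p((t))^{1/p^\infty}$. The completion of $\mathbb Q_p^{\rm ab}$ tilts to that of $\bar{\mathbb F}_p((t))^{1/p^\infty}$; see [Sc], [Ka]. The lemma follows. ∎

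Let $(k_0,\varpi)$ be $(\mathbb Q,p)$ or $(\mathbb F_p(t),t)$, and let $\hat k_0$ be the $\varpi$-adic completion of $k_0$.

**Theorem 5.2.** *Let $K$ be a nearly tame, fully wild algebraic extension of $\hat k_0$. Then $\operatorname{Th}(K,v,\varpi)$ is axiomatized by the following:*

1. *the field is nearly tame and fully wild, and has the characteristic of $K$;*
2. *the residue field satisfies $\operatorname{Th}(Kv)$;*
3. *$\varpi\neq0$, and the pointed value group satisfies $\operatorname{Th}(vK,v\varpi)$;*
4. *for each $f\in k_0[X]$, the statement that $f$ has a root, or that it has none, as is true in $K$.*

*Proof.* Let $K'$ be another model of these axioms. Let $F$ and $F'$ be the relative algebraic closures of $k_0$ in $K$ and $K'$. They are perfect and henselian of rank one. By Krasner's lemma, $G_K\cong G_F$ and $F$ is dense in $K$. In particular, $Fv=Kv$ and $vF=vK$, and $F$ is not separably closed.

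By axiom 4, $F\cong F'$ over $k_0$ [FJ, Lemma 20.6.3]. By F. K. Schmidt's theorem, a field that is not separably closed has at most one henselian valuation of rank one [EP, §4.4]. So we may identify $F$ and $F'$ as valued fields.

Every element of $vF$ is definable from $v\varpi$, so axiom 3 gives $vF\preceq vK'$.

By axiom 2, $Fv$ embeds elementarily into an elementary extension of $K'v$. Since $Fv/\mathbb F_p$ is normal, any two embeddings of $Fv$ into that field differ by an automorphism of $Fv$. So the given inclusion is elementary: $Fv\preceq K'v$.

The field $Fv$ is bounded, and each group $vF/n\,vF$ is finite. The two elementary inclusions therefore give
$$\overline{K'v}=K'v\cdot\overline{Fv},\qquad v\bar K'=vK'+v\bar F .$$
So an automorphism of $\mathrm{RV}(\bar K')$ fixing $\mathrm{RV}(K')$ and $\mathrm{RV}(\bar F)$ is trivial. In other words, $T_{K'}\to T_F$ is injective. The map $G_{K'}\to G_F$ is onto, since $F$ is algebraically closed in $K'$. Hence $P_{K'}\to P_F$ is onto.

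The same reasoning applies to $K$. Corollary 4.3 now gives $K\equiv_FK'$. ∎

*Proof of Theorem A.* A complete, recursively axiomatized theory is decidable. We check that the axioms of Theorem 5.2 are recursive for the four fields.

Axiom 1 is recursive, as noted above. The residue fields are finite or algebraically closed. The pointed value groups are isomorphic to $(\mathbb Z[1/p],1)$ or $(\mathbb Z[1/p],p-1)$. These are decidable by quantifier elimination for dense regular groups in the language with divisibility predicates [RZ], [We]. It remains to decide whether a given $f\in k_0[X]$, of degree $n$, has a root in $K$.

In mixed characteristic, it suffices to give an explicit finite extension of $\mathbb Q_p$ inside $K$ that contains every subextension of degree $\le n$. We can then use the decidability of $\mathbb Q_p$.

For $\mathbb Q_p^{\rm ab}$, the Galois group is $\hat{\mathbb Z}\times\mathbb Z_p^\times$, and a subgroup of index $\le n$ contains all $n!$-th powers. So $\mathbb Q_p(\zeta_m)$ works, with $m=p^{n+2}(p^{n!}-1)$. For $\mathbb Q_p(\zeta_{p^\infty})$, take $m=p^{n+2}$.

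For $\mathbb Q_p(p^{1/p^\infty})$, write $\pi_j=p^{1/p^j}$ and $K_j=\mathbb Q_p(\pi_j)$. We claim that the $K_j$ are the only finite subextensions, so that $K_n$ works.

Every $p$-power root of unity in $K_j$ is $\pm1$. For odd $p$ this follows from degrees. For $p=2$, if $j$ were least with $\sqrt{-1}\in K_j$, then the uniformizer $-\pi_{j-1}$ would be a square in $K_{j-1}$. Now let $\mathbb Q_p\subseteq E\subseteq K_j$ with $[K_j:E]=e$. The norm of $\pi_j$ to $E$ is $\pi_j^e$ times a $p$-power root of unity, so $\pi_j^e\in E$. Comparing degrees gives $E=\mathbb Q_p(\pi_j^e)$, which proves the claim.

In characteristic $p$, factor $f$ over $\mathbb F_p(t)$, and write each irreducible factor as $g(X^{p^j})$ with $g$ separable. That factor has a root in $K$ exactly when $g$ has a root in $\mathbb F_q((t))$. After rescaling, $g$ is monic and integral. Hensel's lemma reduces the question to a finite search modulo $t^{2v(\operatorname{disc}g)+1}$.

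Each completion satisfies the same axioms as the field itself. Finally, Theorem B(1) axiomatizes $k((t))^{1/p^\infty}$ recursively in $\operatorname{Th}(k)$, and $k$ is interpretable in this valued field. ∎

## 6. Burden

An *inp-pattern* is an array of formulas $\varphi_\alpha(X,a_{\alpha,i})$ in which row $\alpha$ is $k_\alpha$-inconsistent for some finite $k_\alpha$, and every choice of one formula from each row is consistent. The *burden* is the supremum of the numbers of rows of such patterns, with $X$ a single variable. It is less than $\infty$ exactly when the theory is NTP$_2$.

The rows may be taken mutually indiscernible and indexed by any infinite order. It then suffices that each row is inconsistent and that one column is consistent. See [Ch] for these facts.

Let $K$ be as in Theorem C. Work in a special elementary extension $\mathbb K$ of large cofinality, with constants for $K$, and put $G=G_{\mathbb K}$. Clearly $\operatorname{bdn}(K)\ge\operatorname{bdn}(\mathrm{RV}(K))$. For the reverse inequality, we may assume that the residue field is NTP$_2$. Then:

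**(†)** *For each finite $p$-group $\Pi$ with a continuous $G$-action, there are only finitely many continuous cocycles $G\to\Pi$.*

Indeed, let $H$ be an open subgroup acting trivially on $\Pi$. A cocycle is determined by its restriction to $H$ and its values on coset representatives. So it suffices that $\operatorname{Hom}(H,\Pi)$ is finite. This is clear in the bounded case.

In the tame case, cyclic extensions of degree $p$ of a finite extension of $\mathbb K$ are unramified. An NTP$_2$ field has finitely many Artin–Schreier extensions [CKS, Theorem 3.1]. Hence the maximal pro-$p$ quotient of $H$ is finitely generated, and (†) follows.

**Lemma 6.1.** *Let $M\preceq\mathbb K$ be small, and let $\tau$ be an automorphism of $\mathrm{RV}(\mathbb K)$ over $\mathrm{RV}(M)$. There is a matching $(h,\iota)$ of $\mathbb K$ with itself such that $\iota$ extends $\tau$, $\iota$ fixes $\mathrm{RV}(\bar M)$ pointwise, and $h(\sigma)|_{\bar M}=\sigma|_{\bar M}$ for all $\sigma\in G$.*

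*Moreover, if $x,x'\in\mathbb K$, any isomorphism $g:M(x')\to M(x)$ over $M$ inducing $\tau$ extends to an isomorphism of algebraic closures over $\bar M$ inducing $\iota$.*

*Proof.* Extend $\tau$ to $\iota$ by (F2). After composing with an element of $G$, we may assume that $\iota$ fixes $\mathrm{RV}(\bar M)$.

In the tame case, $G=T_{\mathbb K}$ and $G_M=T_M$, and we put $h(\sigma)=\iota\sigma\iota^{-1}$. In the bounded case, $G\to G_M$ and $T_{\mathbb K}\to T_M$ are isomorphisms. So $\iota$ commutes with $T_{\mathbb K}$, and we put $h=\mathrm{id}$.

By (F1) and (F2), $g$ has an extension to algebraic closures inducing $\iota$. Its restriction to $\bar M$ lies in $P_M$. Composing with a suitable element of $P_{\mathbb K}$ makes this restriction trivial. ∎

By Corollary 3.5, $\mathrm{id}_M\cup\tau$ is elementary. Compactness then shows that every $M$-definable subset of $\mathrm{RV}(\mathbb K)$ is definable in the structure $\mathrm{RV}(\mathbb K)$ over $\mathrm{RV}(M)$. We refer to this as *stable embeddedness*.

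An *RV-formula over $M$* has the form $\psi(\mathrm{rv}f_1(X),\dots,\mathrm{rv}f_m(X))$, where $f_i\in M[X]$ and $\psi$ is a formula of the RV-structure. The next proposition replaces the hypothesis of quantifier elimination in [Sin].

**Proposition 6.2.** *Let $(a_{n,q})$ be an indiscernible sequence of field tuples, indexed by $\mathbb Z\times\mathbb Q$ with the lexicographic order. Put $b_n=(a_{n,q})_{q\in\mathbb Q}$. Let $M_n\supseteq b_n$ be small models such that $(M_n,b_n)_{n\in\mathbb Z}$ is indiscernible. Suppose that $\varphi(x,a_{0,0})$ holds, and let $\Theta(X,M_0)$ be the set of RV-formulas over $M_0$ true of $x$.*

*If $\bigcup_n\Theta(X,M_n)$ is consistent, then so is $\{\varphi(X,a_{n,0}):n\in\mathbb Z\}$.*

*Proof.* By Ramsey's theorem and compactness, choose a realization $x'$ of the union over which $(M_n,b_n)_n$ is indiscernible. Inside $\bar{\mathbb K}$, put
$$F_n=K(b_n),\qquad A_n=\bar F_n,\qquad B_n=\overline{F_n(x')},\qquad P_n=P(B_n/A_n(x')).$$
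Define $F,A,B,P_*$ in the same way, using all the $b_n$ together.

**Step 1: $P_*\to P_n$ is onto.** Algebraically closed valued fields are NIP. By shrinking of indiscernibles [Sim, Theorem 3.33], each quantifier-free valued field formula over $K(x')$ has constant truth value on increasing tuples from some final segment of $(a_{n,q})$. Any finite tuple can be shifted into that segment, using the indiscernibility of the blocks $b_n$ over $x'$. So the whole sequence is quantifier-free indiscernible over $K(x')$, in the language of valued fields.

For each finite $J\subseteq\{n\}\times\mathbb Q$, choose an order embedding $\mathbb Z\times\mathbb Q\to\{n\}\times\mathbb Q$ fixing $J$ pointwise. It induces an embedding $F(x')\to F_n(x')$. Take an ultrafilter $\mathcal U$ on the set of such $J$ containing every set $\{J:J\supseteq J_0\}$.

We obtain an embedding $j:F(x')\to B_n^{\mathcal U}$ that is diagonal on $F_n(x')$ and sends $F$ into $A_n^{\mathcal U}$. Extend $j$ to $B$. After composing with the ultrapower of an element of $\mathcal D(B_n/F_n(x'))$, we may assume that $j$ is diagonal on $B_n$.

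For $\pi\in P_n$, the automorphism $\pi^{\mathcal U}$ fixes $j(A(x'))$ pointwise and acts trivially on $\mathrm{RV}$. It therefore preserves $j(B)$, and $j^{-1}\pi^{\mathcal U}j\in P_*$ extends $\pi$.

**Step 2: a finite Galois condition implies $\varphi$.** The map $x'\mapsto x$ gives an isomorphism $g:M_0(x')\to M_0(x)$. It induces a partial elementary map of $\mathrm{RV}(\mathbb K)$, which extends to an automorphism. Apply Lemma 6.1 to obtain $(h,\iota)$ and to extend $g$. Define an action of $G$ on $B_0$ by
$$\rho_0(\sigma)=g^{-1}h(\sigma)g .$$
It agrees with the natural action on $A_0(x')$ and on $\mathrm{RV}(B_0)$. Thus $\rho_0(\sigma)\sigma^{-1}\in P_0$.

Call an embedding $f:B_0\to\bar{\mathbb K}$ *admissible* if it is the identity on $A_0$ and induces the identity on $\mathrm{RV}(B_0)$. If $f$ is admissible and $\rho_0$-equivariant, then Corollary 3.5 applies to $gf^{-1}$. So $\varphi(f(x'),a_{0,0})$ holds.

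Such embeddings are the realizations of a partial type of the form (2). By compactness, there is a finite set $S_0\subseteq B_0$ containing $x'$ such that, for admissible $f$,
$$f(\rho_0(\sigma)b)=\sigma f(b)\ \text{ for all }b\in S_0,\ \sigma\in G\quad\Longrightarrow\quad\varphi(f(x'),a_{0,0}).\tag{3}$$
Enlarge $S_0$ so that it is closed under conjugation over $F_0(x')$.

For each $n$, take an automorphism of $\mathbb K$ over $x'$ sending $b_0$ to $b_n$, and extend it to $\bar{\mathbb K}$. Transporting the data gives an action $\rho_n$ on $B_n$ with $\rho_n(\sigma)\sigma^{-1}\in P_n$. It also gives a set $S_n$ of size $|S_0|$ satisfying the analogue of (3).

**Step 3: gluing the actions.** The group $P_*$ is normal in $\mathcal D=\mathcal D(B/F(x'))$. Let $\Omega$ be the fixed field of $P_*$, and put $E_n=\Omega(S_n)$. These fields are $\mathcal D$-stable, and $E_n/\Omega$ is a Galois $p$-extension of degree at most $|S_0|!$.

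By Step 1, $\rho_n(\sigma)$ extends to an element of the coset $P_*\sigma\subseteq\mathcal D$. So there is a unique automorphism $\rho_n^*(\sigma)$ of $E_n$ that acts as $\sigma$ on $\Omega$ and as $\rho_n(\sigma)$ on $S_n$. This defines a continuous action $\rho_n^*$.

Choose a $\mathcal D$-stable extension $E/\Omega$ of maximal degree among those contained in infinitely many $E_n$. For those $n$, the restriction of $\rho_n^*$ to $E$ is determined by the cocycle
$$\sigma\mapsto\rho_n^*(\sigma)\sigma^{-1}\in\operatorname{Gal}(E/\Omega).$$
By (†), infinitely many of these restrictions coincide.

Fix $m$. Among those indices, choose distinct $n_1,\dots,n_m$ with
$$E_{n_i}\cap(E_{n_1}\cdots E_{n_{i-1}})=E\qquad(2\le i\le m).$$
This is possible because a finite compositum has finitely many subfields over $\Omega$, and each $\mathcal D$-stable one properly containing $E$ lies in only finitely many $E_n$.

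Let $C=E_{n_1}\cdots E_{n_m}$. Its Galois group over $\Omega$ is the fibre product of the groups $\operatorname{Gal}(E_{n_i}/\Omega)$ over $\operatorname{Gal}(E/\Omega)$. So the actions $\rho^*_{n_i}$ glue to a homomorphism $G\to\mathcal D/\operatorname{Gal}(B/C)$. Since $\operatorname{Gal}(B/C)$ is pro-$p$, Lemma 2.2(a) and (F3) lift it to $\rho:G\to\mathcal D$.

We have $\rho(\sigma)\in P_*\sigma$. So $\rho$ agrees with the natural action on $A(x')$ and on $\mathrm{RV}(B)$. Theorem 3.4 gives a $\rho$-equivariant embedding $f:B\to\bar{\mathbb K}$ over $A$ inducing the identity on $\mathrm{RV}(B)$. By (3), the element $f(x')\in\mathbb K$ satisfies $\varphi(X,a_{n_i,0})$ for all $i\le m$. As $m$ was arbitrary and the sequence is indiscernible, the proposition follows. ∎

### Proof of Theorem C

Take an inp-pattern in one field variable, with mutually indiscernible rows of field tuples indexed by $\mathbb Z\times\mathbb Q$. Let $x$ realize column $(0,0)$. By Ramsey's theorem and compactness, extend the blocks of the rows to mutually indiscernible sequences of models $(M_{\alpha,n})_{n\in\mathbb Z}$.

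By Proposition 6.2, for each $\alpha$ some RV-formula over $M_{\alpha,0}$ is true of $x$ and has inconsistent translates $\theta_{\alpha,n}$ along the row. These form a pattern of the same depth. We now move all its formulas to a common centre, following the idea of [Ch], [CS] and [Sin].

Say that a formula is *centred at* $c\in\bar{\mathbb K}$ if its truth at $s\in\mathbb K$ depends only on $\mathrm{rv}(s-c)$. If $\theta$ is centred at $c$ and $d\neq c$, then
$$\theta(X)\wedge\mathrm{rv}(X-d)\ne\mathrm{rv}(c-d)\quad\text{is centred at }d,\tag{4}$$
because the second conjunct implies $v(X-c)\le v(X-d)$.

**One centre per formula.** Among the roots of the nonzero polynomials in $\theta_{\alpha,0}$, choose $c$ closest to $x$. Every $s\in\mathbb K$ with $\mathrm{rv}(s-c)=\mathrm{rv}(x-c)$ satisfies $\theta_{\alpha,0}$. The same holds if $c$ is replaced by any point at least as close to $x$.

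In the tame case, we may take $c\in M_{\alpha,0}$. Indeed, the conjugates of $c$ over this model are also conjugate over $\mathbb K$, so they are equally close to $x$. In a finite Galois extension of $M_{\alpha,0}$ containing $c$, tameness gives an integral element $a$ of trace $1$. Replace $c$ by $\operatorname{Tr}(ac)$.

In the bounded case, $c$ lies in a finite extension of $\mathbb K$ defined over $K$, and it is coded by a tuple from $M_{\alpha,0}$.

In both cases, replace $\theta_{\alpha,0}$ by
$$\forall X'\,\big(\mathrm{rv}(X'-c)=\mathrm{rv}(X-c)\to\theta_{\alpha,0}(X')\big),$$
and do likewise along the row. Each $\theta_{\alpha,n}$ is now centred at a point $c_{\alpha,n}$.

**One centre per row.** Extend the rows by indices $\pm\infty$, keeping mutual indiscernibility. Consider a row whose centres $c_n$ are not constant. For one choice of $d\in\{c_{-\infty},c_{+\infty}\}$, the elements $\mathrm{rv}(c_n-d)$, $n\in\mathbb Z$, are pairwise distinct. Otherwise indiscernibility would give, for $i<j<k$, both $v(c_i-c_j)>v(c_j-c_k)$ and the reverse inequality.

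If $\mathrm{rv}(x-d)=\mathrm{rv}(c_0-d)$, replace the row by the pairwise inconsistent formulas $\mathrm{rv}(X-d)=\mathrm{rv}(c_n-d)$. Otherwise, strengthen its formulas as in (4). We still have an indiscernible pattern indexed by $\mathbb Z$, with column $0$ realized by $x$. Row $\alpha$ now has a constant centre $d_\alpha$.

**One centre for all rows.** Put $d=d_0$, and consider a row with $d_\alpha\neq d$. Suppose that $\mathrm{rv}(x-d)=\mathrm{rv}(d_\alpha-d)$. Then the nonempty set
$$\{s\in\mathbb K:\mathrm{rv}(s-d)=\mathrm{rv}(d_\alpha-d)\}$$
is contained in $\theta_{0,0}(\mathbb K)$. Row $0$ is indiscernible over $d$ and $d_\alpha$, so this set is contained in every $\theta_{0,n}(\mathbb K)$. This contradicts the inconsistency of row $0$. Hence we can apply (4) to centre every row at $d$.

**Passing to RV.** If $v(s-d)$, for $s\in\mathbb K$, attains a maximum at $s=d'$, then all our formulas are also centred at $d'\in\mathbb K$. If there is no maximum, then $\mathrm{rv}(s-d)\in\mathrm{RV}(\mathbb K)$ for every $s\in\mathbb K$. In either case, the pattern descends to one of the same depth in a single RV-variable. By stable embeddedness, it is a pattern in the structure $\mathrm{RV}(\mathbb K)$. Thus $\operatorname{bdn}(K)=\operatorname{bdn}(\mathrm{RV}(K))$.

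**The Denef–Pas formula.** An angular component identifies $\mathrm{RV}(K)$ with the product $(Kv)^\times\times vK$, whose definable subsets are finite unions of rectangles. As in the last step of [Sin], each row of a pattern may be replaced by a row of rectangles. Such a row is inconsistent in one of the two factors. Conversely, patterns in the two factors can be concatenated. So the burden is $\operatorname{bdn}(Kv)+\operatorname{bdn}(vK)$.

**Assertions 1 and 2.** Every valued field has an elementary extension with an angular component, and passing to a reduct does not increase burden. Ordered abelian groups are NIP [GS], which gives assertion 1. The field $\mathbb F_q((t^{\mathbb Q}))$ is tame, with $\operatorname{bdn}(\mathbb F_q)=0$ and $\operatorname{bdn}(\mathbb Q,+,<)=1$. This gives assertion 2.

**Assertion 3.** Let $K_0=\bar{\mathbb F}_p((t))^{1/p^\infty}$. Choose $1\ne\sigma\in P_{K_0}$, and let $K\subseteq\bar K_0$ be its fixed field. Then $K$ is perfect and henselian of rank one, so it is nearly tame. Its absolute Galois group is procyclic, so it is bounded.

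The value group of $K$ is $\mathbb Q$, and its residue field is $\bar{\mathbb F}_p$. So $\bar K/K$ is a proper immediate extension, and $K$ has defect. Algebraically closed valued fields have burden $1$, and $\mathrm{RV}(K)=\mathrm{RV}(\bar K)$. Hence $\operatorname{bdn}(K)=1$. ∎

The hypothesis "tame or bounded" cannot simply be dropped. The field $\mathbb F_p((t))^{1/p^\infty}$ has infinitely many Artin–Schreier extensions, so it has TP$_2$ by [CKS].
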